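\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sr}{\mathsf r}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks
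\title{\textbf{Large data modified wave operators, asymptotic completeness and the optimal cascade rate for a half wave Schr\"odinger equation on the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the long time behavior of the equation
\[
(i\partial_t+\partial_x^2-|D_y|)U=\pm|U|^2U
\]
on $\R_x\times\R_y$. Let $\sigma,s>\frac12$. For every final state $G_0$ with $\jb{x}^\sigma G_0\in L^2_xH^s_y$, of arbitrary size, we construct near $t=+\infty$ a solution which follows the non chiral cubic Szeg\H o flow of $G_0$. Conversely, every small initial datum in these spaces generates a global solution with such a behavior. The $L^2_xH^s_y$ norm of these solutions is at most $\exp(C\sqrt{\ln t})$, and for generic small data $\sqrt{\ln t}$ cannot be replaced by a function of smaller order. Previously, X.~Chen had obtained modified wave operators for small and more regular final states, and solutions growing like $\ln t$. The main tool is a sharp bound $\exp(C\sqrt\tau)$ for the Sobolev norms and for the Lipschitz constant of the cubic Szeg\H o flow on the line.
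\end{abstract}

\tableofcontents

\section{Introduction}
Our subject is the half wave Schr\"odinger equation
\begin{equation}\label{hws}
(i\partial_t+\cA)U=\mu|U|^2U,\qquad \cA:=\partial_x^2-|D_y|,\qquad (x,y)\in\R\times\R,
\end{equation}
with $\mu=\pm1$. It conserves the mass and the Hamiltonian
\[
\frac12\int\big(|\partial_xU|^2+||D_y|^{1/2}U|^2\big)\,dxdy+\frac\mu4\int|U|^4\,dxdy .
\]
The known local theory \cite{BIK} requires $s>\frac12$ derivatives in $y$, which these quantities do not control. The linear flow disperses only in $x$, so the nonlinearity is long range. Its cumulative effect is described by the non chiral cubic Szeg\H o equation
\begin{equation}\label{res}
i\partial_\tau\widehat G=\Pi_+(|\widehat G_+|^2\widehat G_+)+\Pi_-(|\widehat G_-|^2\widehat G_-),\qquad G(0)=G_0 .
\end{equation}
Here $\widehat G(\xi,y)=\frac1{2\pi}\int e^{-ix\xi}G(x,y)\,dx$, the operators $\Pi_\pm$ project onto positive and negative frequencies in $y$, and $G_\pm=\Pi_\pm G$.

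\subsection{Some earlier results}
\subsubsection{The cubic Szeg\H o equation}
For each $\xi$, and up to a reflection, \eqref{res} consists of two copies of
\begin{equation}\label{sz}
i\partial_\tau u=\Pi_+(|u|^2u),\qquad u(0)=u_0\in H^s_+(\R):=\Pi_+H^s(\R).
\end{equation}
G\'erard and Grellier introduced this equation on the circle and found its Lax pair \cite{GG10}. On the line, Pocovnicu proved global well-posedness for $s\ge\frac12$ \cite{P1} and found a solution whose $H^s$ norm grows like $\tau^{2s-1}$ \cite{P2}. G\'erard and Pushnitski showed that generic trajectories are unbounded in $H^1$ \cite{GP1} and gave an explicit formula for the flow \cite{GP2}. See \cite{GG26} for the long time behavior in $H^{1/2}$.

The best upper bound that we know of for $\|u(\tau)\|_{H^s}$ is exponential. It comes from Peller's theorem and requires $u_0\in\dot B^1_{1,1}$. On the circle, superpolynomial growth is generic \cite{GG17}, and the existence of exponentially growing solutions is listed as an open problem in \cite{BE}.

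\subsubsection{The half wave Schr\"odinger equation}
On $\R_x\times\mathbb T_y$, Xu \cite{Xu} proved both the existence and the completeness of modified wave operators for small data, by the method of Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}. On the plane, the result closest to ours is the following one. The space $\mathcal Y^+$ in it requires, among other conditions, that $G_0$, $xG_0$ and $|D_x|G_0$ belong to $H^N$ with $N\ge3$, and that their Fourier transforms in $x$ belong to $L^\infty_\xi(L^2\cap\dot B^1_{1,1})_y$. The space $\mathcal Y$ is a larger one of the same kind.

\begin{theorem}[X. Chen \cite{Chen}]\label{chen}
If $\|G_0\|_{\mathcal Y^+}$ is small, then \eqref{hws} with $\mu=1$ has a solution on $[0,\infty)$ such that $e^{-it\cA}U(t)-G(\pi\ln t)\to0$ in $\mathcal Y$. Some of these solutions satisfy $\|U(t)\|_{L^2_xH^1_y}\simeq\ln t$ for large $t$.
\end{theorem}

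Asymptotic completeness and the density of the growing solutions are left open in \cite{Chen}.

\subsubsection{Large final states for the Schr\"odinger equation}
For the one dimensional cubic NLS, modified wave operators for large final states in weighted spaces were constructed by Kawamoto and Mizutani \cite{KM} in the defocusing case, and by Shen and Wu \cite{SW} for both signs. There the resonant dynamics is an explicit rotation of the phase, whose linearization grows linearly in $\ln t$.

\subsection{Main results}
Throughout the paper we fix a real number $s>\frac12$ and an integer $k\ge0$. For $0\le\sigma<1$ we set
\[
\|F\|_{\Sigma^\sigma}:=\sum_{j=0}^k\|\jb x^\sigma\partial_x^jF\|_{L^2_xH^s_y}.
\]
The choice $k=0$ gives the weakest assumptions. For $\frac12<\sigma<1$, a \emph{$\Sigma^\sigma$ solution} on an interval $I\subset[0,\infty)$ is a solution of \eqref{hws} with $e^{-it\cA}U\in C(I;\Sigma^\sigma)$ and $\partial_x^jU\in L^4_{\rm loc}(I;L^\infty_xH^s_y)$ for $j\le k$. The second condition is automatic away from $t=0$.

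We say that $U$ \emph{has the final state} $G_0$ if, for some $\sigma'\in(\frac12,1)$ and $\gamma>0$, we have $G_0\in\Sigma^{\sigma'}$, $U$ is a $\Sigma^{\sigma'}$ solution for large $t$, and
\begin{equation}\label{scat}
\|e^{-it\cA}U(t)-G(\mu\pi\ln t)\|_{\Sigma^{\sigma'}}=O(t^{-\gamma})\qquad\text{as }t\to\infty .
\end{equation}
Our first theorem has neither a smallness assumption nor a Besov assumption.

\begin{theorem}[Modified wave operators]\label{wave}
Let $\frac12<\sigma'<\sigma<1$ and $R>0$. There is $T\ge1$ such that every $G_0$ with $\|G_0\|_{\Sigma^\sigma}\le R$ is the final state of a unique $\Sigma^{\sigma'}$ solution $U$ on $[T,\infty)$. This solution satisfies \eqref{scat} for all $\gamma<(\sigma-\sigma')/2$, and the map $G_0\mapsto e^{-iT\cA}U(T)$ is continuous from $\Sigma^\sigma$ to $\Sigma^{\sigma'}$. If $R$ is small, $U$ extends to $[0,\infty)$.
\end{theorem}

Let $\cO^\sigma$ be the set of $U_0\in\Sigma^\sigma$ such that the solution with $U(0)=U_0$ exists on $[0,\infty)$ and has a final state.

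\begin{theorem}[Asymptotic completeness]\label{complete}
Let $\frac12<\sigma<1$. The set $\cO^\sigma$ is open in $\Sigma^\sigma$. In particular it contains a ball centered at $0$. For $U_0\in\cO^\sigma$ the final state is unique and belongs to $\Sigma^{\sigma'}$ for all $\sigma'<\sigma$. Moreover \eqref{scat} holds whenever $\frac12<\sigma'<\sigma$ and $\gamma<(\sigma-\sigma')/2$.
\end{theorem}

\begin{theorem}[Optimal cascade rate]\label{cascade}
Let $\frac12<\sigma<1$.
\begin{enumerate}
\item[(i)] If $U$ has a final state, there is $C$ such that $\|U(t)\|_{L^2_xH^s_y}\le\exp(C\sqrt{\ln t})$ for large $t$.
\item[(ii)] For $U_0$ in a dense subset of $\cO^\sigma$ and every $r\in(\frac12,s]$,
\[
\|U(t)\|_{L^2_xH^r_y}\ge\exp\Big(\frac{\sqrt{\ln t}}{(\ln\ln t)^{k+1}}\Big)\qquad\text{for all sufficiently large }t .
\]
\item[(iii)] Let $\omega(t)>0$ tend to $0$ as $t\to\infty$. For $U_0$ in a dense $G_\delta$ subset of $\cO^\sigma$ and every $r\in(\frac12,s]$,
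\[
\limsup_{t\to\infty}\frac{\ln\|U(t)\|_{L^2_xH^r_y}}{\omega(t)\sqrt{\ln t}}=\infty .
\]
\end{enumerate}
\end{theorem}

All three theorems rest on the following one. It shows in particular that no solution of \eqref{sz} grows exponentially.

\begin{theorem}[Sharp bounds for the Szeg\H o flow on the line]\label{szego}
\leavevmode
\begin{enumerate}
\item[(i)] Let $s>\frac12$ and $R,\theta>0$. There is $C=C(s,R,\theta)$ with the following property. If $A\ge1$, and if $u_0,\tilde u_0\in H^s_+$ have norms at most $R$ in $H^{1/2}$ and at most $A$ in $H^s$, then for all $\tau\in\R$
\begin{align}
\|u(\tau)\|_{H^s}&\le A^\theta e^{C\jb\tau^{1/2}}\|u_0\|_{H^s},\label{growth}\\
\|u(\tau)-\tilde u(\tau)\|_{H^r}&\le A^Ce^{C\jb\tau^{1/2}}\|u_0-\tilde u_0\|_{H^r},\qquad r\in\{0,s\}.\label{lip}
\end{align}
\item[(ii)] There are $\kappa>0$ and rational solutions $u_N$, $N\ge1$, such that for every $r>\frac12$
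\[
\sup_N\|u_N(0)\|_{H^r}<\infty,\qquad \|u_N(\kappa N^2)\|_{H^r}\ge c_rN^{-1/2}e^{(r-\frac12)N},\quad c_r>0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We have $\mathcal Y^+\subset\Sigma^\sigma$ when $k+s\le N$, so Theorem \ref{wave} applies to every element of $\mathcal Y^+$. The convergence is measured in $\Sigma^{\sigma'}$, not in $\mathcal Y$. For $s\ge1$, Theorem \ref{cascade}(ii) gives on $\cO^\sigma$, with a faster rate, the density expected at the end of Section 5 of \cite{Chen}.

We do not solve the global Cauchy problem for large data. For this reason the solution with a large final state is obtained only on $[T,\infty)$, and we do not claim that $\cO^\sigma=\Sigma^\sigma$.
\end{remark}

The proof of Theorem \ref{szego}(i) uses no uniform $L^\infty$ bound on $u$. We show that, at each fixed point $y$, the resolvent of the Hankel operator solves a $2\times2$ linear differential system in time which is entire in the spectral parameter. The difference of two solutions is then a contour integral around the spectrum. On a contour at distance $\delta$ from the spectrum, the time evolution costs $e^{\delta|\tau|}$, while the resolvent costs essentially $e^{C/\delta}$ by conservation of the $H^{1/2}$ norm. This explains the exponent $\frac12$.

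To pass to \eqref{hws}, we prove that its linearization around a solution of \eqref{res} grows more slowly than any power of $t$. This is the strategy used by Shen and Wu \cite{SW} for NLS. As in their work, high frequencies in $\xi$ are handled by a normal form. At low frequencies their explicit Fuchsian system is not available, and \eqref{lip} takes its place.

\subsection{Structure of the paper}
Section 2 sets up the equation for the profile. Section 3 separates the resonant part of the nonlinearity from the rest. Section 4 contains the proof of Theorem \ref{szego}, and Section 5 the estimate for the linearized equation. Theorems \ref{wave}, \ref{complete} and \ref{cascade} are proved in Section 6. Two elementary lemmas are left to the Appendix.

\section{Preliminaries}
\subsection{Notation and norms}
We write $\jb a=1+|a|$ and use this weight in the Sobolev norms. Constants $C,c>0$ may depend on $s$, $k$, the other exponents in play, and the bound called $R$. The symbol $t^{o(1)}$ stands for a quantity bounded by $C_\varepsilon t^\varepsilon$ for every $\varepsilon>0$.

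For functions $f(\xi,y)$ we define
\[
\|f\|_\sigma:=\sum_{j=0}^k\|\xi^jf\|_{H^\sigma_\xi H^s_y},\qquad
\|f\|_Z:=\sup_\xi\jb\xi^k\|f(\xi)\|_{H^s},\qquad
\|f\|_E:=\sup_\xi\|f(\xi)\|_{H^{1/2}} .
\]
The space $X^\sigma$ with norm $\|\cdot\|_\sigma$ is the image of $\Sigma^\sigma$ under $F\mapsto\widehat F$. For $\sigma>\frac12$ it is an algebra, and $\|f\|_E\le\|f\|_Z\lesssim\|f\|_\sigma$. Let $\delta_hf(\xi,y)=f(\xi+h,y)-f(\xi,y)$. For $0<\sigma<1$ we have
\begin{equation}\label{diff}
\|f\|_\sigma^2\simeq\|f\|_0^2+\int_{|h|\le1}\|\delta_hf\|_0^2\,\frac{dh}{|h|^{1+2\sigma}} .
\end{equation}

\subsection{Duhamel formula}
Let $S_t=e^{iD_\xi^2/(4t)}$. This operator is unitary on $H^\sigma_\xi H^s_y$, and
\begin{equation}\label{St}
\|(S_t^{\pm1}-1)f\|_{H^{\sigma'}_\xi H^s_y}\lesssim t^{-(\sigma-\sigma')/2}\|f\|_{H^\sigma_\xi H^s_y},\qquad0\le\sigma'\le\sigma<1 .
\end{equation}
As in \cite{HN}, we use the factorization
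\[
e^{it\cA}F(x,y)=\Big(\frac\pi{it}\Big)^{1/2}e^{ix^2/(4t)}\big(e^{-it|D_y|}S_t\widehat F\big)\Big(\frac x{2t},y\Big),\qquad t>0 .
\]
Call $f(t)=\widehat{e^{-it\cA}U(t)}$ the \emph{profile} of $U$. Then \eqref{hws} becomes $i\partial_tf=\cN^t(f):=\cN^t[f,f,f]$, where
\[
\cN^t[f_1,f_2,f_3]=\frac{\mu\pi}tS_t^{-1}e^{it|D_y|}\big(W_1\overline{W_2}W_3\big),\qquad W_j=e^{-it|D_y|}S_tf_j .
\]
This trilinear map commutes with translations in $\xi$. It obeys the Leibniz rule for multiplication by $i\xi$, which corresponds to $\partial_x$. Put
\[
[f]_t:=\sum_{j=0}^k\|S_t(\xi^jf)\|_{L^\infty_\xi H^s_y}=\Big(\frac t\pi\Big)^{1/2}\sum_{j=0}^k\|\partial_x^jU\|_{L^\infty_xH^s_y}.
\]
For $\sigma>\frac12$, Sobolev embedding and \eqref{St} give
\begin{equation}\label{bracket}
[f]_t\lesssim\|f\|_\sigma,\qquad[f]_t\lesssim\|f\|_Z+t^{-c}\|f\|_\sigma .
\end{equation}
Since $H^s_y$ is an algebra, the Leibniz rule gives the first of the following estimates. The second one follows from the first and \eqref{diff}. In both, $(a,b,d)$ runs over the permutations of $(1,2,3)$:
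\begin{align}
\|\cN^t[f_1,f_2,f_3]\|_0&\lesssim t^{-1}\min\|f_a\|_0[f_b]_t[f_d]_t,\label{tri0}\\
\|\cN^t[f_1,f_2,f_3]\|_\sigma&\lesssim t^{-1}\max\|f_a\|_\sigma[f_b]_t[f_d]_t .\label{tri}
\end{align}

\begin{lemma}\label{local}
Let $\frac12<\sigma<1$. A profile $f(t_0)\in X^\sigma$ at a time $t_0\ge0$ determines a unique maximal $\Sigma^\sigma$ solution, which continues as long as $\|f\|_\sigma$ stays bounded. Let $I\ni t_0$ be a compact interval of existence. Then the solutions with nearby profiles at $t_0$ exist on $I$ and depend continuously on these profiles. If $f(t_0)\in X^{\sigma_1}$ with $\sigma<\sigma_1<1$, then $f\in C(I;X^{\sigma_1})$.
\end{lemma}
\begin{proof}
The one dimensional Strichartz estimate and Minkowski's inequality give
\[
\|e^{it\cA}F\|_{L^4_tL^\infty_xH^s_y}\lesssim\|F\|_{L^2_xH^s_y}.
\]
On an interval $J$ use the norm $\|f\|_J=\sup_J\|f\|_\sigma+\|t^{-1/2}[f]_t\|_{L^4(J)}$. By \eqref{tri},
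\[
\Big\|\int_{t_0}^t\cN^{t'}[f_1,f_2,f_3]\,dt'\Big\|_J\lesssim\int_J\|\cN^{t}[f_1,f_2,f_3]\|_\sigma\,dt\lesssim|J|^{1/2}\prod_j\|f_j\|_J .
\]
The contraction principle therefore applies on intervals whose length depends only on $\|f(t_0)\|_\sigma$. The last assertion follows from \eqref{tri} and Gronwall's inequality.
\end{proof}

\section{Structure of the nonlinearity}
In this section $\frac12<\sigma'<\sigma<1$. We expand $\cN^t$ into the sixteen terms
\[
\Pi_{\epsilon_0}\cN^t[\Pi_{\epsilon_1}f_1,\Pi_{\epsilon_2}f_2,\Pi_{\epsilon_3}f_3],\qquad\epsilon_j=\pm1 .
\]
Let $\cN^t_0$ be the sum of the two terms in which all signs agree, and let $\widetilde\cN^t=\cN^t-\cN_0^t$. On the range of $\Pi_\pm$, the operator $e^{-it|D_y|}$ is the translation by $\pm t$. Hence
\[
\cN_0^t(f)=\frac{\mu\pi}tS_t^{-1}\cR(S_tf),\qquad\cR(f):=\sum_\pm\Pi_\pm(|f_\pm|^2f_\pm).
\]
The associated trilinear maps obey the Leibniz rule for $i\xi$. So \eqref{St} and the algebra property yield
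\begin{equation}\label{reserr}
\Big\|\cN_0^t(f)-\frac{\mu\pi}t\cR(f)\Big\|_{\sigma'}\lesssim t^{-1-(\sigma-\sigma')/2}\|f\|_\sigma^3 .
\end{equation}

\subsection{The fast oscillations}
Each term of $\widetilde\cN^t$ involves two waves which travel in opposite directions.

\begin{lemma}\label{fast}
Let $Y=L^2(\R^2)$ or $Y=X^\sigma$, and let $f_1,f_2,f_3$ be independent of time. For $1\le t_1\le t_2$,
\[
\Big\|\int_{t_1}^{t_2}\widetilde\cN^t[f_1,f_2,f_3]\,dt\Big\|_Y\lesssim t_1^{-1/2}\min\|f_a\|_Y\|f_b\|_\sigma\|f_d\|_\sigma .
\]
\end{lemma}
\begin{proof}
By the Leibniz rule we may assume $k=0$. We pair one term with $f_0$ in the dual of $Y$, and we may assume $f_j=\Pi_{\epsilon_j}f_j$. We measure $f_0$ in $Y'$, $f_a$ in $Y$ and the other two functions in $X^\sigma$.

Take a real $\chi\in C_c^\infty(\R)$ with $\int\chi^4=1$, and let $\alpha_j(z)=\|\chi(y-z)f_j\|$. Then $\|\alpha_j\|_{L^\infty}\lesssim\|f_j\|$, and Plancherel's theorem in $z$ gives $\|\alpha_j\|_{L^2}\lesssim\|f_j\|$. Moreover $\|\chi(y-z)W_j\|=\alpha_j(z-\epsilon_jt)$. Inserting $1=\int\chi(y-z)^4dz$, we bound the pairing by
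\[
C\int_{t_1}^\infty\frac1t\int_\R\prod_{j=0}^3\alpha_j(z-\epsilon_jt)\,dz\,dt .
\]
There are $i,j$ with $\epsilon_i\ne\epsilon_j$. The product of these two factors has norm $2^{-1/2}\|\alpha_i\|_{L^2}\|\alpha_j\|_{L^2}$ in $L^2_{t,z}$. The product of the other two is bounded in $L^\infty_tL^2_z$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The equation for the remainder}
If $G$ solves \eqref{res}, then $g(t)=\widehat G(\mu\pi\ln t)$ solves
\begin{equation}\label{g}
i\partial_tg=\frac{\mu\pi}t\cR(g).
\end{equation}
Write $\widetilde\cN^t(g(t))=\widetilde\cN^t(g(t_1))+\int_{t_1}^t\partial_{t'}\widetilde\cN^t(g(t'))\,dt'$. Fubini's theorem, Lemma \ref{fast} and the bound $\|\partial_tg\|_\sigma\lesssim t^{-1}\|g\|_\sigma^3$ give
\begin{equation}\label{fastg}
\Big\|\int_{t_1}^{t_2}\widetilde\cN^t(g(t))\,dt\Big\|_\sigma\lesssim t_1^{-1/2}\Big(1+\sup_{[t_1,t_2]}\|g\|_\sigma\Big)^5 .
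\end{equation}
Let $\cL_g(t)$ be the differential of $\cN^t$ at $g(t)$. It is a real linear operator. If $i\partial_t\rho=\widetilde\cN^t(g)$, then $f=g+\rho+v$ solves the profile equation if and only if
\begin{equation}\label{v}
i\partial_tv=\cL_gv+\cQ(v),
\end{equation}
where
\[
\cQ(v):=\cN^t(g+\rho+v)-\cN^t(g)-\cL_gv+\cN_0^t(g)-\frac{\mu\pi}t\cR(g).
\]
Suppose that, at a time $t\ge1$, we have $1+\|g\|_\sigma+t^{1/2}\|\rho\|_\sigma\le M$, and that $\rho,v,v'$ lie in the unit ball of $X^{\sigma'}$. Then \eqref{tri} and \eqref{reserr} give
\begin{equation}\label{Q}
\begin{aligned}
\|\cQ(v)\|_{\sigma'}&\lesssim M^3t^{-1}\big(t^{-(\sigma-\sigma')/2}+\|v\|_{\sigma'}^2\big),\\
\|\cQ(v)-\cQ(v')\|_{\sigma'}&\lesssim M^3t^{-1}\big(t^{-1/2}+\|v\|_{\sigma'}+\|v'\|_{\sigma'}\big)\|v-v'\|_{\sigma'} .
\end{aligned}
\end{equation}

\section{The resonant system}
\subsection{The Lax pair and a contour formula}
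For $u\in H^s_+$, the Hankel and Toeplitz operators on $L^2_+$ are
\[
Hf=H_uf=\Pi_+(u\bar f),\qquad\sT f=\Pi_+(|u|^2f).
\]
We use the following facts from \cite{GG10,P1}. The operator $H$ is antilinear, and $H^2$ is self-adjoint with $0\le H^2\le\|u\|_{H^{1/2}}^2$. Equation \eqref{sz} has a unique solution in $C^1(\R;H^s_+)$, which conserves the $L^2$ and $H^{1/2}$ norms. It satisfies $\partial_\tau H=[\frac i2H^2-i\sT,H]$, that is,
\begin{equation}\label{lax}
\partial_\tau H=-i(\sT H+H\sT-H^3).
\end{equation}

\begin{lemma}\label{hankel}
Let $r\ge0$. For $f\in L^2_+\cap L^\infty$ we have
\begin{equation}\label{Hinf}
\|H_uf\|_{H^r}\le\|u\|_{H^r}\|f\|_{L^\infty}.
\end{equation}
If $r\ne\frac12$, the Hilbert--Schmidt norm of $H_u$ on $H^r_+$ is at most $C_r\|u\|_{H^{\max(r,1/2)}}$.
\end{lemma}
\begin{proof}
Let $P_\eta$ be the projection onto frequencies larger than $\eta\ge0$. Since $\bar f$ has negative frequencies, $P_\eta(u\bar f)=P_\eta(\bar fP_\eta u)$. So $\|P_\eta H_uf\|_{L^2}\le\|f\|_{L^\infty}\|P_\eta u\|_{L^2}$. Squaring and integrating against $d\jb\eta^{2r}$, and adding the case $\eta=0$, gives \eqref{Hinf}.

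If $u_\eta$ denotes the Fourier transform of $u$, the squared Hilbert--Schmidt norm is a multiple of
\[
\int_0^\infty\!\!\int_0^\infty\frac{\jb\eta^{2r}}{\jb\zeta^{2r}}|u_{\eta+\zeta}|^2d\zeta\,d\eta\le\int_0^\infty|u_\eta|^2\jb\eta^{2r}\int_0^\eta\frac{d\zeta}{\jb\zeta^{2r}}\,d\eta\lesssim\|u\|^2_{H^{\max(r,1/2)}} .\qedhere
\]
\end{proof}

Let $\|u\|_{H^{1/2}}\le R$ and $z\in\mathbb C\setminus[0,R^2]$. The operator $H^2$ is compact on $H^s_+$, so $H^2-z$ is invertible on this space. For a function of $z$ write $a^\sharp(z)=\overline{a(\bar z)}$. We define
\[
w=(H^2-z)^{-1}u,\qquad m=1-\overline{Hw},\qquad
\Psi=\begin{pmatrix}m&zw^\sharp\\ w&m^\sharp\end{pmatrix}.
\]
Then $\Psi-I$ is holomorphic in $z$ with values in $H^s$. Resolvent vectors such as $w$ are a standard tool in the spectral theory of the Szeg\H o equation \cite{GG17}. We use them pointwise in $y$.

\begin{proposition}\label{contour}
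We have $\det\Psi=1$. Let $u,\tilde u$ solve \eqref{sz}, with $H^{1/2}$ norms at most $R$, and let $\Psi_\tau,\tilde\Psi_\tau$ be their matrices at time $\tau$. Put $\sD=\operatorname{diag}(1,e^{-iz\tau})$ and $\Gamma_\delta=\{z:\operatorname{dist}(z,[0,R^2])=\delta\}$. Then, at every point $y$,
\begin{equation}\label{formula}
u(\tau)-\tilde u(\tau)=\frac1{2\pi i}\oint_{\Gamma_\delta}\Big[\tilde\Psi_\tau\sD\tilde\Psi_0^{-1}\big(\tilde\Psi_0-\Psi_0\big)\sD^{-1}\Psi_\tau^{-1}\Big]_{21}dz .
\end{equation}
\end{proposition}
\begin{proof}
For $f\in L^2_+$ we have $\bar uf=\Pi_+(\bar uf)+\overline{Hf}$. Multiplying by $u$ and projecting, we obtain
\begin{equation}\label{localT}
\sT f=|u|^2f-u\overline{Hf}+H^2f .
\end{equation}
The first identity also shows that $n:=m+\bar uw\in1+H^s_+$. Since $zw=H^2w-u=-\Pi_+(um)$, the function $h:=zw+um$ has only negative frequencies. Thus $h^\sharp\in H^s_+$, and
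\[
\det\Psi=mm^\sharp-zww^\sharp=nm^\sharp-wh^\sharp\in1+H^s_+ .
\]
As $\det\Psi=(\det\Psi)^\sharp$, the function $\det\Psi-1$ also has only negative frequencies. So it vanishes.

By \eqref{lax}, $\partial_\tau H^2=-i[\sT,H^2]$. Together with $i\partial_\tau u=\sT u$, this gives $i\partial_\tau w=\sT w$. Using \eqref{lax} again, we get $i\partial_\tau(Hw)=(\sT-H^2)Hw$. We now apply \eqref{localT} and $H^2w=zw+u$ to find
\[
i\partial_\tau\begin{pmatrix}m\\ w\end{pmatrix}=\begin{pmatrix}-|u|^2&-z\bar u\\ u&|u|^2+z\end{pmatrix}\begin{pmatrix}m\\ w\end{pmatrix}.
\]
Applying $\sharp$ to these two equations shows that the column $e^{-iz\tau}(zw^\sharp,m^\sharp)$ solves the same system. Hence, at fixed $y$, its fundamental matrix is $M=\Psi_\tau\sD\Psi_0^{-1}$. The coefficients of the system are polynomials in $z$, so $M$ and $M^{-1}$ are entire in $z$.

The matrix in \eqref{formula} equals $\tilde\Psi_\tau\Psi_\tau^{-1}-\tilde MM^{-1}$. The second term is entire and has integral zero. As $z\to\infty$ we have $w=-u/z+O(z^{-2})$ and $m=1+O(z^{-1})$. Therefore
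\[
[\tilde\Psi\Psi^{-1}]_{21}=\tilde wm^\sharp-\tilde m^\sharp w=\frac{u-\tilde u}z+O(z^{-2}),
\]
and \eqref{formula} follows by moving the contour to infinity.
\end{proof}

\subsection{Estimates for solutions of the resonant system}
\begin{lemma}\label{resolvent}
Let $u,\tilde u\in H^s_+$ have norms at most $R$ in $H^{1/2}$ and at most $A$ in $H^s$, where $A\ge1$. Let $\theta>0$, $0<\delta\le1$ and $z\in\Gamma_\delta$. Then, with $C=C(s,R,\theta)$,
\begin{align*}
\|\Psi\|_{L^\infty}&\le e^{C/\delta}A^\theta,&\|\Psi-I\|_{H^s}&\le e^{C/\delta}A^\theta\|u\|_{H^s},\\
\|\Psi-\tilde\Psi\|_{L^2}&\le e^{C/\delta}A^\theta\|u-\tilde u\|_{L^2},&\|\Psi-\tilde\Psi\|_{H^s}&\le e^{C/\delta}A^C\|u-\tilde u\|_{H^s}.
\end{align*}
\end{lemma}
\begin{proof}
Assume $\theta<1$ and choose $r\in(0,\frac12)$ with $(1-\theta)r+\theta s>\frac12$. By Lemma \ref{hankel}, the trace norm of $H^2$ on $H^r_+$ is at most $C$, independently of $A$. Its nonzero eigenvalues $z_j$ lie in $(0,R^2]$, and their sum is at most $C$.

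For a trace class operator $K$ with $I+K$ invertible, one has
\[
\|(I+K)^{-1}\|\le\frac{\exp(\operatorname{Tr}|K|)}{|\det(I+K)|},
\]
see \cite[Ch.~V, Theorem 5.1]{GK}. We take $K=-H^2/z$ and use $|z|\ge\delta$ and $|1-z_j/z|^{-1}\le1+z_j/\delta$. This gives
\[
\|w\|_{H^r}+\|Hw\|_{H^r}\le e^{C/\delta}.
\]
Put $Q=1+\|w\|_{L^\infty}+\|Hw\|_{L^\infty}$. From \eqref{Hinf} and $zw=H(Hw)-u$ we get
\[
\|w\|_{H^s}+\|Hw\|_{H^s}\le2\delta^{-1}Q\|u\|_{H^s}.
\]
Since $\|f\|_{L^\infty}\lesssim\|f\|_{H^r}^{1-\theta}\|f\|_{H^s}^\theta$, we obtain $Q\le e^{C/\delta}(AQ)^\theta$. As $\theta$ is arbitrary, the first two estimates follow.

For the differences, note that $\tilde H-H=H_{\tilde u-u}$ and
\begin{align*}
(\tilde H^2-z)(\tilde w-w)&=\tilde u-u-\tilde HH_{\tilde u-u}w-H_{\tilde u-u}Hw,\\
\tilde H\tilde w-Hw&=\tilde H(\tilde w-w)+H_{\tilde u-u}w .
\end{align*}
The resolvent has norm at most $\delta^{-1}$ on $L^2_+$, so \eqref{Hinf} gives the third estimate. The fourth follows in the same way once we know that the resolvent has norm at most $(CA/\delta)^C$ on $H^s_+$. To check this, let $(H^2-z)f=h$. By \eqref{Hinf},
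\[
\delta\|f\|_{H^s}\le\|h\|_{H^s}+CA^2\|f\|_{L^\infty}\le\|h\|_{H^s}+CA^2\big(\delta^{-1}\|h\|_{L^2}\big)^{1-\frac1{2s}}\|f\|_{H^s}^{\frac1{2s}},
\]
and Young's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{szego}(i)]
Fix $\tau$. Take $\delta=\jb\tau^{-1/2}$ and
\[
A_*=\max(A,\|u(\tau)\|_{H^s},\|\tilde u(\tau)\|_{H^s}).
\]
In this proof $\Lambda$ denotes any factor which is bounded by $A_*^\theta\exp(C_\theta\jb\tau^{1/2})$ for every $\theta>0$. On $\Gamma_\delta$ we have $\|\sD\|\|\sD^{-1}\|\le e^{\delta|\tau|}$. Since $\det\Psi=1$, the entries of $\Psi^{-1}$ are those of $\Psi$ up to signs. So \eqref{formula} and Lemma \ref{resolvent} give
\begin{equation}\label{prelip}
\|u(\tau)-\tilde u(\tau)\|_{L^2}\le\Lambda\|u_0-\tilde u_0\|_{L^2},\qquad\|u(\tau)-\tilde u(\tau)\|_{H^s}\le\Lambda A_*^C\|u_0-\tilde u_0\|_{H^s}.
\end{equation}
We first let $\tilde u$ range over the translates of $u$, so that $A_*=\max(A,\|u(\tau)\|_{H^s})$. We claim that
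\begin{equation}\label{pregrowth}
\|u(\tau)\|_{H^s}\le\Lambda\|u_0\|_{H^s}.
\end{equation}
If $s\le1$, this follows from the first inequality in \eqref{prelip} and the description of $H^s$ by differences. If $s>1$, we divide \eqref{formula} by the size of the translation and pass to the limit:
\[
\partial_yu(\tau)=-\frac1{2\pi i}\oint_{\Gamma_\delta}\big[\Psi_\tau\sD\Psi_0^{-1}(\partial_y\Psi_0)\sD^{-1}\Psi_\tau^{-1}\big]_{21}dz .
\]
For $a\in\mathbb C+H^s$ and $b\in H^s$, the fractional Leibniz rule \cite{GO}, with exponents $\frac{2s}{s-1}$ and $2s$, and the Gagliardo--Nirenberg inequality give
\[
\|a\,\partial_yb\|_{\dot H^{s-1}}\lesssim\|a\|_{L^\infty}\|b\|_{\dot H^s}+\big(\|a\|_{L^\infty}\|b\|_{\dot H^s}\big)^{\frac1s}\big(\|b\|_{L^\infty}\|a\|_{\dot H^s}\big)^{1-\frac1s}.
\]
We take for $b$ an entry of $\Psi_0-I$, and for $a$ a product of three entries of $\Psi_0$ and $\Psi_\tau$. Lemma \ref{resolvent} and the conservation of the $L^2$ norm give
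\[
\|u(\tau)\|_{H^s}\le\Lambda\|u_0\|_{H^s}+\Lambda\|u_0\|_{H^s}^{1/s}\|u(\tau)\|_{H^s}^{1-1/s},
\]
and \eqref{pregrowth} follows by Young's inequality.

Finally, \eqref{pregrowth} implies $A_*^{1-\theta}\le A\exp(C_\theta\jb\tau^{1/2})$ for every $\theta\in(0,1)$. Inserting this into \eqref{pregrowth} proves \eqref{growth}. Then \eqref{lip} follows from \eqref{prelip} and from \eqref{growth} applied to both solutions.
\end{proof}

\begin{corollary}\label{gbounds}
Let $\frac12<\sigma<1$, $t_0>0$ and $A\ge1$. Let $g(t_0)\in X^\sigma$ satisfy $\|g(t_0)\|_E\le R$ and $\|g(t_0)\|_Z\le A$. Then \eqref{g} has a unique solution in $C((0,\infty);X^\sigma)$. With $e_t=\exp(C\jb{\ln(t/t_0)}^{1/2})$,
\[
\|g(t)\|_E=\|g(t_0)\|_E,\qquad\|g(t)\|_Z\le A^{11/10}e_t,\qquad\|g(t)\|_\sigma\le A^Ce_t\|g(t_0)\|_\sigma .
\]
Two such solutions satisfy $\|g(t)-\tilde g(t)\|_Y\le A^Ce_t\|g(t_0)-\tilde g(t_0)\|_Y$ for $Y=L^2$ and $Y=X^0$. The linearized flow of \eqref{g} from $t_0$ to $t$ has norm at most $A^Ce_t$ on $L^2$.
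\end{corollary}
\begin{proof}
Equation \eqref{g} is a differential equation with a polynomial vector field on $X^\sigma$. We apply Theorem \ref{szego}(i) with $\theta=\frac1{10}$ to $g_+(\xi,y)$ and $g_-(\xi,-y)$ for each $\xi$. For the bound in $X^\sigma$, we use \eqref{lip} to compare the solutions at $\xi$ and at $\xi+h$, and then \eqref{diff}. This bound gives global existence. The last assertion follows by differentiating the Lipschitz estimate in directions belonging to $X^\sigma$, which is dense in $L^2$.
\end{proof}

\subsection{Solutions with the fastest growth}
We now prove Theorem \ref{szego}(ii). We use the matrix form of the rational solutions, which goes back to \cite{P2,GP1,GP2} and which we verify directly. Close singular values were used to produce large growth on the circle in \cite{GG17}. Here their squares form an arithmetic progression.

\medskip\noindent\textbf{1. The solution.} Let $\phi(x)=2+\frac2\pi\arcsin(2x-1)$, which maps $[0,1]$ onto $[1,3]$. For $1\le j,l\le N$ put
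\[
\lambda_j=\sqrt{1+j/N},\qquad\nu_j=\frac{\sqrt{\phi(j/N)}}{\lambda_j},\qquad\mathsf C_{jl}=\frac{\lambda_j\nu_j\nu_l}{\lambda_j+\lambda_l}.
\]
Let $\sL=\operatorname{diag}(\lambda_j)$, let $b$ be the column $(\nu_j)$, and set
\[
p(\tau)=e^{-i\tau\sL^2}\sL b,\qquad\sa(\tau)=-i\mathsf C+\int_0^\tau pp^*\,d\tau' .
\]
The identities
\begin{equation}\label{lyap}
\sa-\sa^*=-ibb^*,\qquad\sa\sL^2-\sL^2\sa^*=-ipp^*
\end{equation}
hold at $\tau=0$. In each of them both sides have the same derivative, so they hold for all $\tau$.

By the first identity the eigenvalues of $\sa$ have nonpositive imaginary parts. Suppose that $\sa\zeta=y\zeta$ with $y$ real. The first identity gives $b^*\zeta=0$ and $\sa^*\zeta=y\zeta$. The second then gives $p^*\zeta=0$ and $\sa\sL^2\zeta=y\sL^2\zeta$. So $\ker(\sa-y)$ is invariant under $\sL^2$ and orthogonal to $p$. The $\lambda_j$ are distinct and no $p_j$ vanishes, so this kernel is trivial.

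Hence the entries of $\sr=(y-\sa)^{-1}$ belong to $L^2_+$, and \eqref{lyap} reads
\begin{equation}\label{rr}
\sr^*bb^*\sr=i(\sr-\sr^*),\qquad\sr pp^*\sr^*=i(\sr\sL^2-\sL^2\sr^*).
\end{equation}
Define $u(\tau,y)=b^*\sr p$. Then $|u|^2=ip^*(\sr-\sr^*)p$, and
\[
|u|^2u=ib^*\sr pp^*\sr p+b^*\sr\sL^2p-b^*\sL^2\sr^*p .
\]
The first two terms add up to $i\partial_\tau u$, and the last one has only negative frequencies. So $u$ solves \eqref{sz}.

\medskip\noindent\textbf{2. The norm at $\tau=0$.} Put $\mathsf v=\sL^{1/2}b$ and $\mathsf G_{jl}=\mathsf v_j\mathsf v_l/(\lambda_j+\lambda_l)$. The matrix $\mathsf G=\sL^{-1/2}\mathsf C\sL^{1/2}$ is symmetric and positive definite. Let $\gamma_1\le\dots\le\gamma_N$ be its eigenvalues, with orthonormal eigenvectors $e_n$. Then
\[
u(0,y)=\mathsf v^*(y+i\mathsf G)^{-1}\mathsf v=\sum_n\frac{|\mathsf v^*e_n|^2}{y+i\gamma_n}.
\]
Since $\sL\mathsf G+\mathsf G\sL=\mathsf v\mathsf v^*$, we have $|\mathsf v^*e_n|^2\ge2\gamma_n$. The Fourier transforms of the summands all have the same phase. Keeping the first one, we get $\|u(0)\|_{H^r}\ge c_r\gamma_1^{1/2-r}$.

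The geometric series $(\lambda_j+\lambda_l)^{-1}=\sum_{n\ge0}(1-\lambda_j)^n(1+\lambda_l)^{-n-1}$ has ratio of modulus less than $\frac14$. Keeping $N-1$ terms, we approximate $\mathsf G$ by a matrix of rank less than $N$ with an error of norm $O(N4^{-N})$. Thus $\gamma_1\lesssim e^{-N}$, and
\begin{equation}\label{big}
\|u(0)\|_{H^r}\ge c_re^{(r-\frac12)N},\qquad r>\tfrac12 .
\end{equation}

\medskip\noindent\textbf{3. The norm at $\tau=-2\pi qN$.} Here $q$ is a large integer, independent of $N$. At this time the off-diagonal entries of $\int_0^\tau pp^*$ vanish, so that
\[
\sa=\operatorname{diag}(d_j)-i\mathsf C,\qquad d_j=-2\pi qN\phi(j/N).
\]
We claim that $\|\sr\|\le C$, uniformly in $y\in\R$ and $N$. The equation $(y-\sa)\zeta=h$ reads
\begin{equation}\label{comp}
(y-d_j)\zeta_j=h_j-i\nu_j\psi(\lambda_j),\qquad\psi(\lambda):=\sum_l\frac{\lambda}{\lambda+\lambda_l}\nu_l\zeta_l .
\end{equation}
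Let $j_0$ minimize $|y-d_j|$. With $\|\varphi\|_{\rm Lip}=\sup|\varphi|+\sup|\varphi'|$ on $[1,\sqrt2]$, put
\[
\mathcal M=\sup_{\|\varphi\|_{\rm Lip}\le1}\Big|\sum_{j\ne j_0}\varphi(\lambda_j)\nu_j\zeta_j\Big| .
\]
Then $\|\psi\|_{\rm Lip}\lesssim\mathcal M+|\zeta_{j_0}|$. By \eqref{comp}, Lemma \ref{hilbert} and the Cauchy--Schwarz inequality,
\[
\mathcal M+\Big(\sum_{j\ne j_0}|\zeta_j|^2\Big)^{1/2}\le\frac Cq\big(|h|+\mathcal M+|\zeta_{j_0}|\big).
\]
The first identity in \eqref{lyap} gives $|b^*\zeta|^2\le2|h||\zeta|$, whence $|\zeta_{j_0}|\lesssim\mathcal M+(|h||\zeta|)^{1/2}$. For $q$ large, these two estimates imply $|\zeta|\lesssim|h|+(|h||\zeta|)^{1/2}$. This proves the claim.

By \eqref{rr} we now have $|b^*\sr|\le C$. Taking the trace in the second identity of \eqref{rr} and integrating by residues, we also have $\int|\sr p|^2dy=2\pi\operatorname{Tr}\sL^2\le4\pi N$. Since $\partial_y^nu=(-1)^nn!\,b^*\sr^{n+1}p$, it follows that $\|\partial_y^nu\|_{L^2}\le C_n\sqrt N$ for $n\ge1$. The first identity of \eqref{rr} gives $\|u\|_{L^2}^2=2\pi|p|^2\le6\pi N$.

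Let $\kappa=2\pi q$. These bounds and \eqref{big} show that the solutions
\[
u_N(\tau)=N^{-1/2}u(\tau/N-\kappa N)
\]
have the required properties. This completes the proof of Theorem \ref{szego}.\qed

\section{The linearized equation}
Fix $\frac12<\sigma<1$. Given $T>1$, we put $\ell=\ln T$ and call $f\in X^\sigma$ \emph{$(R,T)$-admissible} if
\[
\|f\|_E\le R,\qquad\|f\|_Z\le\exp(\ell^{3/5}),\qquad\|f\|_\sigma\le\exp(\ell^{19/20}).
\]
For a solution $g$ of \eqref{g}, let $\cP(t,t')$ be the real linear propagator of $i\partial_tv=\cL_gv$.

\begin{proposition}\label{linear}
Let $\frac12<\sigma'\le\sigma$, let $T$ be large in terms of $R$, and let $g(T)$ be $(R,T)$-admissible. For $t,t'\in I=[T,T^{5/4}]$, in either order,
\[
\|\cP(t,t')\|_{X^0\to X^0}\le\exp(C\ell^{9/10}),\qquad\|\cP(t,t')\|_{X^{\sigma'}\to X^{\sigma'}}\le\exp(C\ell^{19/20}).
\]
\end{proposition}
\begin{proof}
By Corollary \ref{gbounds} and \eqref{bracket}, we have on $I$
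\begin{equation}\label{onI}
\|g\|_Z+[g]_t\le\exp(C\ell^{3/5}),\qquad\|g\|_\sigma\le\exp(C\ell^{19/20})=T^{o(1)}.
\end{equation}
Suppose that a propagator is bounded by $T^{o(1)}$ on $I$. By Duhamel's formula, a perturbation of size $t^{-1}T^{-c}\|v\|$ at most doubles this bound when $T$ is large. We call such perturbations \emph{negligible}. In Steps 1 to 3 the norm is that of $L^2(\R^2)$.

\medskip\noindent\textbf{1. Removal of the fast oscillations.} Write $\cL_g=\cL_0+\widetilde\cL$, according to $\cN^t=\cN_0^t+\widetilde\cN^t$. By Lemma \ref{fast} and the argument leading to \eqref{fastg}, the operator $\mathcal J(t)=-i\int_T^t\widetilde\cL(t')\,dt'$ has norm at most $T^{-1/2+o(1)}$. The function $v_1=v-\mathcal Jv$ solves
\[
i\partial_tv_1=\cL_0v_1+\cL_0\mathcal Jv-i\mathcal J\partial_tv,
\]
and the last two terms are negligible. Put $V=S_tv_1$ and $\tau=\ln t$. By \eqref{St}, we can replace $S_tg$ by $g$ in the coefficients. Up to negligible terms, we obtain
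\begin{equation}\label{V}
i\partial_\tau V=\tfrac14e^{-\tau}D_\xi^2V+\sA V+\sB V,
\end{equation}
where
\[
\sA V=2\mu\pi\sum_\pm\Pi_\pm(|g_\pm|^2V_\pm),\qquad\sB V=\mu\pi\sum_\pm\Pi_\pm(g_\pm^2\overline{V_\pm}).
\]
The operator $\sA$ is self-adjoint and $\sB$ is antilinear. By Corollary \ref{gbounds} and \eqref{onI}, there is a number $\Lambda=\exp(C\ell^{3/5})$ which bounds $\|\sA\|$, $\|\sB\|$, $\|\partial_\tau\sB\|$ and the propagator of $i\partial_\tau V=(\sA+\sB)V$.

We need a better bound on $\sB$. At fixed $\xi$ it is a direct sum of two Hankel operators. By Lemma \ref{hankel} with $r=0$,
\begin{equation}\label{B}
\|\sB\|\lesssim\sup_{\xi,\pm}\|g_\pm^2\|_{H^{1/2}}\lesssim R\sup_{\pm}\|g_\pm\|_{L^\infty}\lesssim\ell^{3/10}.
\end{equation}
The last step is the Brezis--Gallouet inequality
\[
\|u\|_{L^\infty}\lesssim\|u\|_{H^{1/2}}\sqrt{\ln K}+K^{1/2-s}\|u\|_{H^s},\qquad K\ge2,
\]
with $\ln K=C\ell^{3/5}$.

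\medskip\noindent\textbf{2. A model equation.} Let $\Omega$ be either a nonnegative constant or the operator $\frac14\max(D_\xi^2,T^{4/3})$. Let $\Omega_0$ be the bottom of its spectrum. We claim that the propagator of
\begin{equation}\label{model}
i\partial_\tau V=e^{-\tau}\Omega V+\sA V+\sB V
\end{equation}
is bounded by $\exp(C\ell^{9/10})$, uniformly in $\Omega$. We split the time interval into at most three intervals.

\emph{Case 1: $e^{-\tau}\Omega_0\ge\Lambda^2$.} If $\Omega$ is not a constant, this is the only case, because $\frac43>\frac54$. The antilinear operator
\[
\sK=e^\tau\int_0^\infty e^{-a\Omega}\,\sB\,e^{-a\Omega}\,da
\]
satisfies
\[
e^{-\tau}(\Omega\sK+\sK\Omega)=\sB,\qquad\|\sK\|\le\frac{\Lambda e^\tau}{2\Omega_0}\le\frac12,\qquad\|\partial_\tau\sK\|\le\frac{\Lambda e^\tau}{\Omega_0}.
\]
Therefore $V_1=V+\sK V$ solves
\[
i\partial_\tau V_1=(e^{-\tau}\Omega+\sA)V_1+\big(i\partial_\tau\sK-\sA\sK-\sK(\sA+\sB)\big)V .
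\]
For unbounded $\Omega$, this computation is justified by conjugating with $\exp(ie^{-\tau}\Omega)$. The last term is $O(\Lambda^2e^\tau\Omega_0^{-1}\|V\|)$, and the integral of $\Lambda^2e^\tau\Omega_0^{-1}$ over this interval is at most $1$. So the propagator is bounded by a constant.

\emph{Case 2: $\Lambda^{-1}\le e^{-\tau}\Omega_0\le\Lambda^2$.} This interval has length at most $3\ln\Lambda\lesssim\ell^{3/5}$. The energy estimate and \eqref{B} give the bound $\exp(C\ell^{3/5}\ell^{3/10})$.

\emph{Case 3: $e^{-\tau}\Omega_0\le\Lambda^{-1}$.} We treat $e^{-\tau}\Omega$, whose integral is at most $\Lambda^{-1}$, as a perturbation of $\sA+\sB$. Gronwall's inequality gives the bound $e\Lambda$. The claim is proved.

\medskip\noindent\textbf{3. Localization in frequency.} Let $\chi(x)=\cos(\pi x/2)$ for $|x|\le1$ and $\chi(x)=0$ otherwise. For $j\ge0$ put $\chi_j(x)=\chi(T^{-1/6}|x|-j)$. Then $\sum_j\chi_j^2=1$, and $\chi_j(D_\xi)$ commutes with $\Pi_\pm$ and with complex conjugation. Set
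\[
\Omega_j=\tfrac14j^2T^{1/3}\quad\text{if }j\le T^{1/2}+1,\qquad\Omega_j=\tfrac14\max(D_\xi^2,T^{4/3})\quad\text{otherwise}.
\]
On the range of $\chi_j(D_\xi)$, the operator $e^{-\tau}(\frac14D_\xi^2-\Omega_j)$ is $O(T^{-1/6})$ in the first case and zero in the second. By Lemma \ref{comm}(ii) and \eqref{onI},
\[
\sum_j\|[\chi_j(D_\xi),\sA+\sB]V\|^2\le T^{-c}\|V\|^2 .
\]
Thus, if $V$ solves \eqref{V}, the sequence $(\chi_j(D_\xi)V)_j$ solves the direct sum of the equations \eqref{model} with $\Omega=\Omega_j$, up to a negligible term. This sequence has the same norm as $V$. We conclude that $\|\cP(t,t')\|_{L^2\to L^2}\le\exp(C\ell^{9/10})$.

\medskip\noindent\textbf{4. Higher norms.} Let $v(t)=\cP(t,t')v_0$, and let $P$ denote factors of the form $\exp(C\ell^{9/10})$. By Lemma \ref{comm}(i),
\[
\|[\jb{D_y}^s,\cL_g]v\|_{L^2}\lesssim t^{-1}[g]_t^2\|v\|_{L^2_\xi H^{s-\alpha}_y}.
\]
Duhamel's formula and interpolation give
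\[
\sup_I\|v\|_{L^2_\xi H^s_y}\le P\|v_0\|_{L^2_\xi H^s_y}+P\|v_0\|_{L^2}^{\alpha/s}\Big(\sup_I\|v\|_{L^2_\xi H^s_y}\Big)^{1-\alpha/s}.
\]
So $\cP$ is bounded by $P$ on $L^2_\xi H^s_y$. Next, the Leibniz rule gives, for $j\le k$,
\[
\|[(i\xi)^j,\cL_g]v\|_{L^2_\xi H^s_y}\lesssim t^{-1}[g]_t^2\sum_{l<j}\|\xi^lv\|_{L^2_\xi H^s_y}.
\]
The bound on $X^0$ follows by induction on $j$.

Finally, fix $\frac12<\sigma''<\sigma'$. By \eqref{tri0}, for $|h|\le1$,
\[
\|[\delta_h,\cL_g]v\|_0\lesssim t^{-1}\|\delta_hg\|_0\|g\|_{\sigma}\|v\|_{\sigma''}.
\]
We apply Duhamel's formula to $\delta_hv$ and use \eqref{diff} and Minkowski's inequality:
\[
\sup_I\|v\|_{\sigma'}\le P\|v_0\|_{\sigma'}+P\sup_I\|g\|_\sigma^2\,\sup_I\|v\|_{\sigma''}.
\]
We interpolate $X^{\sigma''}$ between $X^0$ and $X^{\sigma'}$ and absorb as before. With \eqref{onI}, this gives the bound on $X^{\sigma'}$.
\end{proof}

\section{Proof of the main results}
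\subsection{Modified wave operators}
\begin{proof}[Proof of Theorem \ref{wave}]
Let $g(t)=\widehat G(\mu\pi\ln t)$. All estimates below are uniform for $\|G_0\|_{\Sigma^\sigma}\le R$. By Corollary \ref{gbounds},
\begin{equation}\label{gtemp}
\|g(t)\|_E\le CR,\qquad\|g(t)\|_\sigma\le\exp(C\jb{\ln t}^{1/2}).
\end{equation}
So $g(T)$ is $(CR,T)$-admissible for all large $T$. We multiply the bounds of Proposition \ref{linear} over consecutive intervals. The values of $\ell$ form a geometric sequence, so that
\begin{equation}\label{Ptemp}
\|\cP(t,t')\|_{X^{\sigma'}\to X^{\sigma'}}\le\exp\big(C(\ln t')^{19/20}\big)=(t')^{o(1)}\qquad\text{for }t'\ge t\gg1 .
\end{equation}
By \eqref{fastg} on dyadic intervals, the integral $\rho(t)=i\int_t^\infty\widetilde\cN^{t'}(g(t'))\,dt'$ converges, and $\|\rho(t)\|_\sigma\le t^{-1/2+o(1)}$.

Let $0<\gamma<\gamma_0:=(\sigma-\sigma')/2$. On the complete metric space
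\[
\mathfrak A=\Big\{v\in C([T,\infty);X^{\sigma'}):\ \|v\|_{\mathfrak A}:=\sup_{t\ge T}t^\gamma\|v(t)\|_{\sigma'}\le1\Big\}
\]
define
\[
\Phi(v)(t)=\int_t^\infty\cP(t,t')\big(i\cQ(v)(t')\big)\,dt' .
\]
By \eqref{Q} and \eqref{Ptemp},
\begin{equation}\label{Phi}
\|\Phi(v)(t)\|_{\sigma'}\le t^{-\min(\gamma_0,2\gamma)+o(1)},\qquad\|\Phi(v)-\Phi(v')\|_{\mathfrak A}\le T^{-\gamma+o(1)}\|v-v'\|_{\mathfrak A}.
\end{equation}
For $T$ large, $\Phi$ is a contraction of $\mathfrak A$. Its fixed point solves \eqref{v}, so $f=g+\rho+v$ is the profile of a solution satisfying \eqref{scat}.

Suppose that two solutions have the final state $G_0$. After decreasing $\sigma'$ and $\gamma$ and increasing $T$, both remainders $v$ belong to $\mathfrak A$. By \eqref{Ptemp}, $\cP(t,t')v(t')\to0$ as $t'\to\infty$, so both are fixed points of $\Phi$. The solutions thus agree for large $t$, and then everywhere by Lemma \ref{local}. In particular the solution does not depend on $\gamma$, and we may fix $T$ by choosing $\gamma=\gamma_0/2$.

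For fixed $v$, the integrand defining $\Phi(v)$ depends continuously on $G_0$, locally uniformly in $(t,t')$. Large values of $t$ or $t'$ contribute uniformly little to $\|\Phi(v)\|_{\mathfrak A}$, since $\min(\gamma_0,2\gamma)>\gamma$. Hence $\Phi(v)$ is continuous in $G_0$, and so is the fixed point of this uniform contraction.

Finally, $G_0=0$ gives $U=0$. So $f(T)$ is small when $G_0$ is small, and Lemma \ref{local} extends the solution to $[0,T]$.
\end{proof}

\subsection{Asymptotic completeness}
The next proposition involves no smallness.

\begin{proposition}\label{trap}
Let $\frac12<\sigma<1$ and $R>0$. There is $T_*$ such that, if $T\ge T_*$ and the profile $f(T)$ is $(R,T)$-admissible, then the solution exists on $[T,\infty)$ and has a final state. If moreover $f(T)\in X^{\sigma_1}$ with $\sigma\le\sigma_1<1$, this final state belongs to $\Sigma^{\sigma_2}$ for all $\sigma_2<\sigma_1$.
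\end{proposition}
\begin{proof}
Fix $\sigma'\in(\frac12,\sigma)$ and $\gamma=(\sigma-\sigma')/4$. Let
\[
T_0=T,\qquad T_{n+1}=T_n^{5/4},\qquad\ell_n=\ln T_n,\qquad I_n=[T_n,T_{n+1}].
\]
We show by induction that $f(T_n)$ is $(R+1,T_n)$-admissible. Assume this up to the index $n$, and let $g_n$ solve \eqref{g} with $g_n(T_n)=f(T_n)$.

\medskip\noindent\textbf{1. Approximation on $I_n$.} Write $f=g_n+\rho+v$ as in \eqref{v}, with $\rho(T_n)=v(T_n)=0$. By \eqref{fastg} and \eqref{onI}, $\|\rho\|_\sigma\le T_n^{-1/2+o(1)}$ on $I_n$. As for \eqref{Q}, the estimates \eqref{tri} and \eqref{reserr} then give
\[
\|\cQ(v)\|_{\sigma'}\le t^{-1}T_n^{o(1)}\big(T_n^{-2\gamma}+\|v\|_{\sigma'}^2\big)
\]
as long as $\|v\|_{\sigma'}\le1$. By Proposition \ref{linear} and a continuity argument, $f$ exists on $I_n$ and
\begin{equation}\label{close}
\sup_{I_n}\|f-g_n\|_{\sigma'}\le T_n^{-\gamma}.
\end{equation}
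By Lemma \ref{local}, $f$ stays in $X^{\sigma_1}$.

\medskip\noindent\textbf{2. The top norm.} We claim that, for $\beta=\sigma$ and $\beta=\sigma_1$,
\begin{equation}\label{top}
\sup_{I_n}\|f\|_\beta\le\exp(C\ell_n^{9/10})\big(1+\|f(T_n)\|_\beta\big).
\end{equation}
By Corollary \ref{gbounds}, $g_n$ satisfies this bound. So does $\|f\|_0$, by \eqref{close}. We split the integral in \eqref{diff} at $|h|=T_n^{-\gamma}$.

For $|h|\ge T_n^{-\gamma}$, we write $f=g_n+(f-g_n)$. The contribution of $f-g_n$ is at most
\[
CT_n^{2\gamma(\beta-\sigma')}\|f-g_n\|_{\sigma'}^2\le C .
\]
For $|h|\le T_n^{-\gamma}$, the translate $f(\cdot+h)$ solves the profile equation, and
\[
\|f(\cdot+h)-g_n\|_{\sigma'}\lesssim T_n^{-\gamma}+|h|^{\sigma-\sigma'}\|g_n\|_\sigma\le T_n^{-c}.
\]
By \eqref{tri0}, $\delta_hf$ therefore solves $i\partial_t\delta_hf=\cL_{g_n}\delta_hf$ up to a term which is negligible in $X^0$. Proposition \ref{linear} gives
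\[
\|\delta_hf(t)\|_0\le\exp(C\ell_n^{9/10})\|\delta_hf(T_n)\|_0 .
\]
Integrating in $h$ proves \eqref{top}.

\medskip\noindent\textbf{3. The induction.} Corollary \ref{gbounds}, \eqref{close} and \eqref{top} give
\begin{align*}
\|f(T_{n+1})\|_E&\le\|f(T_n)\|_E+CT_n^{-\gamma},\\
\|f(T_{n+1})\|_Z&\le\exp\big(\tfrac{11}{10}\ell_n^{3/5}+C\ell_n^{1/2}\big),\\
\|f(T_{n+1})\|_\sigma&\le\exp\big(\ell_n^{19/20}+C\ell_n^{9/10}\big).
\end{align*}
We have $\ell_{n+1}=\frac54\ell_n$ and $(\frac54)^{3/5}>\frac{11}{10}$. For $T_*$ large we also have $C\sum_nT_n^{-\gamma}\le1$. So $f(T_{n+1})$ is $(R+1,T_{n+1})$-admissible.

\medskip\noindent\textbf{4. The final state.} From now on constants may depend on the solution. Iterating \eqref{top} gives $\|f(T_n)\|_{\sigma_1}\le T_n^{o(1)}$. By \eqref{close}, $g_{n+1}-g_n$ is $O(T_n^{-\gamma})$ in $X^0$ at time $T_{n+1}$. Corollary \ref{gbounds} then gives, on $[1,T_{n+1}]$,
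\[
\|g_{n+1}-g_n\|_0\le T_n^{-\gamma+o(1)},\qquad\|g_n\|_{\sigma_1}+\|g_{n+1}\|_{\sigma_1}\le T_n^{o(1)}.
\]
By interpolation, $\|g_{n+1}-g_n\|_{\sigma_2}\lesssim T_n^{-c}$ on this interval for each $\sigma_2<\sigma_1$. Hence $g_n$ converges in $X^{\sigma_2}$ to a solution $g$ of \eqref{g}, and $\|g-g_n\|_{\sigma_2}\lesssim T_n^{-c}$ on $I_n$. With \eqref{close}, this gives $\|f(t)-g(t)\|_{\sigma'}=O(t^{-c})$. The final state is given by $\widehat G_0=g(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
If $g$ and $\tilde g$ correspond to two final states of the same solution, then Corollary \ref{gbounds} and \eqref{gtemp} give
\[
\|g(1)-\tilde g(1)\|_0\le t^{o(1)}\|g(t)-\tilde g(t)\|_0\to0 .
\]
So the final state is unique.

Let $U_0\in\cO^\sigma$. Then \eqref{scat} holds with some exponent $\sigma_0\in(\frac12,\sigma]$. By \eqref{gtemp}, there is $R$ such that
\[
\|f(t)\|_E\le R-1,\qquad\|f(t)\|_{\sigma_0}\le\exp(C\sqrt{\ln t})
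\]
for large $t$. So, for some $T\ge T_*$, $f(T)$ is an interior point of the set of $(R,T)$-admissible elements of $X^{\sigma_0}$. By Lemma \ref{local}, the same holds for all data close to $U_0$ in $\Sigma^\sigma$.

We apply Proposition \ref{trap} with $(\sigma_0,\sigma)$ in place of $(\sigma,\sigma_1)$. It shows that these data belong to $\cO^\sigma$, and that their final states lie in $\Sigma^{\sigma_2}$ for all $\sigma_2<\sigma$. The rate follows from Theorem \ref{wave}, including its uniqueness statement, applied with $\sigma_2$ close to $\sigma$. Finally, $0\in\cO^\sigma$.
\end{proof}

\subsection{Cascade result}
\begin{lemma}\label{dense}
Let $\mathcal D$ be a set which is dense in $\Sigma^{\sigma_1}$ for every $\sigma_1<1$. Then the data whose final state belongs to $\mathcal D$ are dense in $\cO^\sigma$.
\end{lemma}
\begin{proof}
Take $\sigma<\sigma_1<\sigma_2<1$. Since $\cO^\sigma$ is open, it suffices to approximate $U_0\in\cO^\sigma\cap\Sigma^{\sigma_2}$. By Lemma \ref{local}, such a datum belongs to $\cO^{\sigma_2}$. So its final state $G_0$ belongs to $\Sigma^{\sigma_1}$.

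Let $G_0^n\in\mathcal D$ converge to $G_0$ in $\Sigma^{\sigma_1}$. By Theorem \ref{wave}, the corresponding profiles converge in $X^\sigma$ to the profile of $U$ at some fixed time $T$. By Lemma \ref{local}, these solutions extend to $[0,T]$ for large $n$, and their initial data converge to $U_0$.
\end{proof}

We now use the fact that \eqref{res} does not couple different values of $\xi$. The Baire argument below is of the kind used in \cite{GG17,GP1}. Successive bursts covering all large times were used for the half wave equation in \cite{Chen2}.

\begin{proof}[Proof of Theorem \ref{cascade}]
The group $e^{it\cA}$ preserves the $L^2_xH^r_y$ norms, so (i) follows from \eqref{scat} and \eqref{gtemp}. For (ii) and (iii) we take $\mu=1$. If $\mu=-1$, one replaces $u_N(\tau,y)$ by the solution $\overline{u_N(-\tau,-y)}$.

Let $r\in(\frac12,s]$. We apply \eqref{growth} to $u_N$ in $H^r$, with $\theta=1$ and with $\tau$ as the initial time:
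\[
c_rN^{-1/2}e^{(r-\frac12)N}\le\max\big(1,\|u_N(\tau)\|_{H^r}\big)^2\exp\big(C\jb{\tau-\kappa N^2}^{1/2}\big).
\]
Hence there is $\beta=\beta(r)\in(0,1)$ such that, for large $N$,
\begin{equation}\label{window}
\|u_N(\tau)\|_{H^r}\ge e^{\beta N}\qquad\text{whenever}\quad\Big|\frac\tau{\kappa N^2}-1\Big|\le\beta .
\end{equation}

Let $\varepsilon_n=n^{-k-2/3}$ and $\psi_n(\xi)=\varepsilon_n\max(0,1-|\xi-2n|)$. Given a sequence of integers $N_n\to\infty$, let $\mathcal D$ be the set of all $G_0$ of the form
\[
\widehat G_0(\xi,y)=\widehat F(\xi,y)+\sum_{n\ge n_0}\psi_n(\xi)\,u_{N_n}(0,y).
\]
Here $\widehat F\in C_c^\infty(\R^2)$, and $n_0$ is so large that $\widehat F$ vanishes for $\xi\ge2n_0-1$. For $j\le k$, the squared norm of $\xi^j$ times the sum in $H^1_\xi H^s_y$ is $O(\sum_{n\ge n_0}n^{-4/3})$. So $\mathcal D$ satisfies the assumption of Lemma \ref{dense}.

For $G_0\in\mathcal D$, $n\ge n_0$ and $|\xi-2n|\le1$, we have
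\[
\widehat G(\tau,\xi,y)=\psi_n(\xi)\,u_{N_n}(\psi_n(\xi)^2\tau,y).
\]
Suppose that $1\le\varepsilon_n^2\tau/(\kappa N_n^2)\le8$. Then $\psi_n(\xi)^2\tau$ lies in the window of \eqref{window} for a set of $\xi$ of measure at least $c\beta$. Thus, for large $n$,
\begin{equation}\label{lower}
\|G(\tau)\|_{L^2_xH^r_y}\ge c\,\varepsilon_ne^{\beta N_n}.
\end{equation}
By \eqref{scat}, $\|U(t)\|_{L^2_xH^r_y}$ differs from $\|G(\pi\ln t)\|_{L^2_xH^r_y}$ by $o(1)$.

For (ii), take $N_n=\lfloor\varepsilon_n(2^n/\kappa)^{1/2}\rfloor$. For large $n$, \eqref{lower} then holds for all $\tau\in[2^n,2^{n+1}]$, and $N_n\gtrsim\sqrt\tau\,(\ln\tau)^{-k-2/3}$ on this interval. With Lemma \ref{dense}, this proves (ii).

For (iii), define $t_n$ by $\pi\ln t_n=\kappa N_n^2/\varepsilon_n^2$, and choose $N_n\ge n$ so large that $\omega(t_n)\le\varepsilon_n/n$. By \eqref{lower}, for large $n$,
\[
\ln\|U(t_n)\|_{L^2_xH^r_y}\ge\tfrac12\beta N_n\gtrsim n\,\omega(t_n)\sqrt{\ln t_n}.
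\]
So the data satisfying (iii) are dense in $\cO^\sigma$. They form the intersection, over the integers $j\ge2$ and over a sequence of exponents $r$ decreasing to $\frac12$, of the sets
\[
\bigcup_{t\ge j}\Big\{U_0\in\cO^\sigma:\ \|U(t)\|_{L^2_xH^r_y}>\exp\big(j\,\omega(t)\sqrt{\ln t}\big)\Big\}.
\]
These sets are open by Lemma \ref{local}.
\end{proof}

\section{Appendix}
The first lemma uses the notation of Section 4.3. The function $\phi$ was chosen so that the density of the points $d_j$ vanishes at both ends. This avoids a factor $\ln N$.

\begin{lemma}\label{hilbert}
Let $q,N\ge1$ and $y\in\R$, and let $j_0$ minimize $|y-d_j|$. Then $|y-d_j|\ge4q|j-j_0|$. Moreover, with an absolute constant $C$,
\[
\Big|\sum_{j\ne j_0}\frac{\varphi(\lambda_j)\nu_j^2}{y-d_j}\Big|\le\frac Cq\|\varphi\|_{\rm Lip}.
\]
\end{lemma}
\begin{proof}
Since $\phi'\ge4/\pi$, we have $2|y-d_j|\ge|d_j-d_{j_0}|\ge8q|j-j_0|$. Let $\|\varphi\|_{\rm Lip}=1$. At a cost $O(1/q)$, we can replace $y$ by $y+iq$ and include the term $j=j_0$. The sum becomes $\sum_jF(j/N)$, where
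\[
F(x)=\frac{a(x)}{y+iq+2\pi qN\phi(x)},\qquad a(x)=\frac{\varphi(\sqrt{1+x})\,\phi(x)}{1+x}.
\]
As $\phi$ is monotone, the total variation of $F$ is $O(1/q)$. So the sum differs by $O(1/q)$ from
\[
N\int_0^1F(x)\,dx=\frac1{2\pi q}\int_1^3\frac{a(X(\eta))X'(\eta)}{\eta+z}\,d\eta,\qquad z=\frac{y+iq}{2\pi qN}.
\]
Here $X(\eta)=\frac12+\frac12\sin(\frac\pi2(\eta-2))$ is the inverse of $\phi$. Since $X'(1)=X'(3)=0$, the numerator extends by zero to a compactly supported Lipschitz function. Its Cauchy integral is therefore bounded uniformly in $z$.
\end{proof}

\begin{lemma}\label{comm}
(i) If $0<\alpha<\min(1,s-\frac12)$, then $\|[\jb{D_y}^s,b]v\|_{L^2(\R)}\lesssim\|b\|_{H^s}\|v\|_{H^{s-\alpha}}$.

(ii) Let $\sum_j\chi_j(x)^2=1$ and $\sum_j|\chi_j(x)-\chi_j(x')|^2\le\varepsilon^2|x-x'|^2$, with real $\chi_j$. If $\frac12<\sigma<1$ and $0<\alpha<\sigma-\frac12$, then
\[
\Big(\sum_j\|[\chi_j(D_\xi),b]V\|_{L^2(\R^2)}^2\Big)^{1/2}\lesssim\varepsilon^\alpha\|b\|_{H^\sigma_\xi H^s_y}\|V\|_{L^2(\R^2)}.
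\]
\end{lemma}
\begin{proof}
For (i), we use
\[
|\jb\eta^s-\jb{\eta'}^s|\lesssim\jb{\eta-\eta'}^s+\jb{\eta-\eta'}^\alpha\jb{\eta'}^{s-\alpha}
\]
and Young's inequality, noting that $\jb\eta^{\alpha-s}\in L^2$.

For (ii), write $b(\xi,y)=\int e^{ix\xi}\check b(x,y)\,dx$. By Plancherel's theorem and Minkowski's inequality, the left side is at most
\[
\|V\|_{L^2}\int\min(2,\varepsilon|x|)\,\|\check b(x)\|_{L^\infty_y}\,dx\lesssim\varepsilon^\alpha\|V\|_{L^2}\int|x|^\alpha\|\check b(x)\|_{H^s}\,dx .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\end{document}
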